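\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\e}{\mathbf{e}}
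\newcommand{\HH}{\mathsf{H}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\KM}{\phi_{\mathrm{KM}}}
\newcommand{\QMod}{\mathsf{QMod}}
\newcommand{\Chow}{\mathrm{CH}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\Maps}{\mathrm{Maps}}
\newcommand{\Lift}{\mathrm{Lift}}
\newcommand{\Tor}{\mathrm{Tor}}
\DeclareMathOperator{\taut}{taut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\len}{length}

\begin{document}
\title[Abelian varieties in genus $3$ and binary cubic forms]{Genus $3$ Gromov-Witten theory of abelian varieties in families and binary cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

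\begin{abstract}
Oberdieck expressed the tautological projection of the genus $2$ Gromov-Witten invariants of the universal abelian variety over $\CA_h$ as a Shimura lift. We determine the projection of the genus $3$ invariants for all $h\geq 3$. It is a cubic analogue of the Shimura lift of an Eisenstein series, with zeta values of cubic rings in place of Cohen's numbers. For $h \geq 6$ the basic series is also a weighted sum of $f(\tau,1)^{-2h}$ over binary cubic forms $f$. For $h\geq 4$ this was the last genus in which the projection was unknown, and for $h=3$ no projection is needed.

The proof identifies the invariants with Euler characteristics of the spaces of homomorphisms between abelian varieties of dimensions $g=3$ and $h$. For all $g$ and $h$ we show that these Euler characteristics are the coefficients of a quasimodular form of weight $2gh$, and we find its holomorphic anomaly equation.
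\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Overview}
Let $\pi:\CX\to\CA_h$ be the universal principally polarized abelian variety of dimension $h$. Oberdieck \cite{Ob} pushes the virtual class of the space of genus $g$ stable maps to the fibers of $\pi$ forward to $\CA_h$. He conjectures that the resulting cycles are the coefficients of quasimodular forms. His main theorem evaluates their tautological projection for $g=2$, and he shows that the projection vanishes for $g,h\geq 4$. This leaves genus $3$. Here Hilbert modular threefolds take the place of Humbert surfaces, and \cite{Ob} proposes no formula.

We give a closed formula in genus $3$ for every $h\geq 3$. It is obtained from a computation on $\CA_g\times\CA_h$ which we carry out for all $g\leq h$.

\subsection{Quotient invariants}
Chow groups have rational coefficients. A curve class $\beta$ on a principally polarized abelian variety $(X,\theta)$ defines a self-adjoint endomorphism of $X$. We write its characteristic polynomial as
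\[ \chi=t^h-e_1t^{h-1}+\dots+(-1)^he_h,\qquad e_1=\beta\cdot\theta. \]
The \emph{rank} of $\chi$ is the number of its non-zero roots. It is at most $g$ for the class of a genus $g$ stable map. Let $\rho:\Mbar_{g,1}(\pi,\chi)^0\to\CA_h$ be the space of stable maps with characteristic polynomial $\chi$ which send the marking to the origin. For $g\geq 2$ and a polynomial $P$ in the $e_i$, the quotient invariants of \cite{Ob} and their generating series are
\[
N_{g,\chi}^{\CA_h}=\frac{1}{2g-2}\,\rho_*\big(\psi_1\cap[\Mbar_{g,1}(\pi,\chi)^0]^{\vir}\big),
\qquad
F_g^{\CA_h}(P)=\sum_\chi P(e_1,\dots,e_h)\,N_{g,\chi}^{\CA_h}\,q^{e_1}.
\]
We give $e_i$ degree $i$. Let $\lambda_i$ be the Chern classes of the Hodge bundle $\BE_h$. The projection $\taut\gamma$ of a class $\gamma\in\Chow^*(\CA_h)$ is the unique class in the subring generated by the $\lambda_i$ which has the same integrals as $\gamma$ against all $\lambda_h\cdot Q(\lambda_1,\dots,\lambda_h)$ on a toroidal compactification \cite{CMOP}.

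Let $G_k=\frac12\zeta(1-k)+\sum_{n\geq1}\sigma_{k-1}(n)q^n$ and $\QMod=\BC[G_2,G_4,G_6]$. By \cite[Theorem 1.7]{Ob}, Oberdieck's conjectures predict for $h\geq3$ that $F_g^{\CA_h}(P)$ is quasimodular and that
\begin{equation}\label{HAE}
\frac{d}{dG_2}F_g^{\CA_h}(P)=2\delta_{h=3}F_{g-1}^{\CA_h}(e_2P)+F_g^{\CA_h}(\CL_{g,h}P).
\end{equation}
Here $e_0=1$ and
\[
\CL_{g,h}=-2\sum_{i,j\geq1}\ \sum_{0\leq a<\min(i,j)}(i+j-1-2a)\,e_ae_{i+j-1-a}\frac{\partial^2}{\partial e_i\partial e_j}
-4\sum_{i\geq1}(g-i+1)(h-i+1)\,e_{i-1}\frac{\partial}{\partial e_i}.
\]

\subsection{Earlier work}
In genus $1$ the conjectured modularity goes back to Greer and Lian \cite{GL}. Iribar L\'opez \cite{IL} showed that the projection of the genus $1$ series is a multiple of $G_{2h}\lambda_{h-1}$. Modularity of this series in cohomology has since been proved by Garc\'ia, Greer and Iribar L\'opez \cite{GGI} and by Yao \cite{Yao}. The paper \cite{GGI} also reports an independent proof by Cheek, Tamura and Xia. In genus $2$ one has the following.

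\begin{thm}[{Oberdieck \cite[Theorems 1.5 and 1.8]{Ob}}]
Let $h\geq2$, let $E_{5/2}$ be Cohen's Eisenstein series in vector-valued form, and let $\Lift$ be the Shimura lift. With $D=q\frac{d}{dq}$,
\[
\taut F_2^{\CA_h}(e_1^ae_2^b)=-\frac1{360}\frac{h(h-1)}{|B_{2h-2}||B_{2h}|}\,D^a\Lift_{2(h+b)}\big(D^b(G_{2h-2})E_{5/2}\big)\,\lambda_{h-1}\lambda_{h-2}.
\]
\end{thm}

Several ideas below come from elsewhere. Computing tautological projections on Lagrangian Grassmannians is the method of \cite{CMOP}. Greer and Lian \cite{GL} connected homomorphisms of abelian varieties with Kudla-Millson theory \cite{KM}. As in \cite{GGI}, we use the description of the Kudla-Millson form as a Thom form \cite{Ga,Br}. Local densities of alternating forms were determined by Hironaka and Sato \cite{HS}. The divisor sum \eqref{rank3} was suggested by the multiple cover conjecture for abelian threefolds in \cite{BOPY}. Zeta values of maximal cubic orders are known to occur in Eisenstein series on the exceptional group of type $\mathrm{G}_2$ \cite{GGS}, and the sum \eqref{def H} has the shape of the overorder zeta function of Deng and Espinosa \cite{DE}. Sums over binary quadratic forms similar to \eqref{poincare3} were introduced by Zagier \cite{Za}.

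\subsection{The genus $3$ formula}
Let $f=(a,b,c,d)=at_1^3+bt_1^2t_2+ct_1t_2^2+dt_2^3$ be a non-zero integral binary cubic form. Let $R_f$ be the associated cubic ring, which depends only on the $\mathrm{GL}_2(\BZ)$-class of $f$, see \cite{GGS}. If $a\neq0$, it is the subring of $\BQ[\vartheta]/f(\vartheta,1)$ with basis $1,\ a\vartheta,\ a\vartheta^2+b\vartheta$. For a cubic order $\CO$ and a prime $p$ put
\[
\rho_p(\CO)=\begin{cases}1-p^{-1}&\text{if }\CO/p\CO\cong\BF_p[x,y]/(x,y)^2,\\
\prod_{\mathfrak p\mid p}(1-|\CO/\mathfrak p|^{-2})&\text{otherwise,}\end{cases}
\]
where $\mathfrak p$ runs over the maximal ideals of $\CO$ above $p$. We define a rational number $\HH(f)$ as follows.
\begin{itemize}
\item If $f$ has positive discriminant, then $K=R_f\otimes\BQ$ is a product of totally real fields. We sum over the orders between $R_f$ and the maximal order:
\begin{equation}\label{def H}
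\HH(f)=\zeta_K(-1)\sum_{R_f\subset\CO\subset\CO_K}[\CO_K:\CO]^3\prod_p\frac{\rho_p(\CO_K)}{\rho_p(\CO)}.
\end{equation}
\item If $f=l_1^2l_2$ for independent integral linear forms with $l_1$ primitive, then
\[ \HH(f)=\frac1{17280}\sum_{\delta\,\mid\,\det(l_1,l_2)}\delta^5\prod_{p\mid\delta}(1-p^{-4}). \]
\item If $f$ has a triple root, then $\HH(f)=1/362880$.
\item If $f$ has negative discriminant, then $\HH(f)=0$.
\end{itemize}

The \emph{cubic lift} in weight $k$ of a power series $\Phi=\sum_{n \geq 0} \Phi_nq^n$, with insertion $P(e_1,e_2,e_3)$, is
\begin{align*}
\Lift^{(3)}_k(\Phi;P)={}&\frac{\zeta(1-k)\zeta(3-k)}{4}\,\Phi_0\,\HH(1,0,0,0)\,P(0,0,0)\\
&+\frac{\zeta(3-k)}2\,\Phi_0\sum_{\ell,b\geq1}\ell^{k-1}\,\HH(1,b,0,0)\,P(\ell b,0,0)\,q^{\ell b}\\
&+\sum_{\ell,a,b,c\geq1}\ \sum_{d\geq0}\ell^{k-1}a^{k-3}\,\Phi_{\ell d}\,\HH(a,b,c,d)\,P(\ell b,\ell^2ac,\ell^3a^2d)\,q^{\ell b}.
\end{align*}
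Each coefficient is a finite sum, since a form with real roots satisfies $3ac\leq b^2$ and $3bd\leq c^2$. Our main result is the following.

\begin{thm}\label{thm:formula}
For every $h\geq3$ and every polynomial $P(e_1,e_2,e_3)$,
\[
\taut F_3^{\CA_h}(P)=-\frac{16\,h(h-1)(h-2)}{|B_{2h-4}||B_{2h-2}||B_{2h}|}\ \Lift^{(3)}_{2h}(G_{2h-4};P)\ \lambda_{h-1}\lambda_{h-2}\lambda_{h-3}.
\]
\end{thm}

The Chow ring of $\CA_3$ is tautological \cite{vdG3}, so for $h=3$ the formula holds without projection. The series also has a second expression, from which its modularity is visible.

\begin{thm}\label{thm:poincare}
For $h\geq6$ and $q=e^{2\pi i\tau}$,
\begin{equation}\label{poincare3}
\taut F_3^{\CA_h}(1)=\frac{(-1)^h}{8\zeta(2h)}\sum_{f\neq0}\frac{\HH(f)}{f(\tau,1)^{2h}}\ \lambda_{h-1}\lambda_{h-2}\lambda_{h-3},
\end{equation}
where the sum over integral binary cubic forms converges absolutely. For all $h\geq3$ and $P$ homogeneous of degree $n$, the series $\taut F_3^{\CA_h}(P)$ is quasimodular of weight $6h+2n$ and satisfies the projection of \eqref{HAE}.
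\end{thm}

Combining Theorem~\ref{thm:formula} with \cite[Proposition 1.4 and Theorem 4.2]{Ob} gives the descendent series, in the notation of that paper.

\begin{cor}
Let $h\geq3$ and let $\Gamma$ be a homogeneous vertical tautological class on $\CX^{\times n}$. If $\deg\Gamma+\sum k_i=h+n$, then $\taut\CC_3(\tau_{k_1\dots k_n}(\Gamma))$ is given by Theorem~\ref{thm:formula}, with $P$ the reconstruction polynomial $R_{3,\Gamma,k_1,\dots,k_n}$. Otherwise it vanishes.
\end{cor}

\begin{example}
The numbers $362880\,\HH(f)$ needed up to $q^3$ are $1,21,651,5061$ for $f=(1,b,0,0)$ with $b=0,1,2,3$, and
\[
\begin{array}{c|ccccc}
f&(1,2,1,0)&(1,3,1,0)&(1,3,2,0)&(2,3,1,0)&(1,3,3,1)\\ \hline
362880\,\HH(f)&21&-1008&-1470&-210&1
\end{array}
\]
Theorem~\ref{thm:formula} gives
\begin{align*}
F_3^{\CA_3}(1)&=\tfrac1{2880}\big(-\tfrac1{504}+21q+6363q^2-993516q^3+\dots\big)\lambda_2\lambda_1,\\
\taut F_3^{\CA_4}(1)&=\tfrac1{3024}\big(\tfrac1{480}+21q-7245q^2+4565820q^3+\dots\big)\lambda_3\lambda_2\lambda_1\\
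&=\tfrac1{1451520}\big(E_4^6+8640E_4^3\Delta-10368000\Delta^2\big)\lambda_3\lambda_2\lambda_1,
\end{align*}
where $E_4=240G_4$ and $\Delta$ is the discriminant form. A modular form of weight $24$ is determined by its first three coefficients, so the coefficient of $q^3$ is a check.
\end{example}

\subsection{Homomorphisms of abelian varieties in general}
Let $\Maps_\chi\to\CA_g\times\CA_h$ be the stack of homomorphisms $\varphi:A\to X$ such that $\varphi\varphi^\dagger$ has characteristic polynomial $\chi$. Here $\varphi^\dagger$ is the adjoint for the principal polarizations. In \cite[Section 1.10]{Ob} it is asked how the virtual classes of these stacks extend to compactifications for $g,h\geq4$, and whether the extensions are quasimodular. We answer this for their integrals against $\lambda$-classes. On a toroidal compactification all such integrals are universal multiples of
\[ m_{g,h}(\chi)=2^{u-g-h}\,e_{\mathrm{orb}}(\Maps_\chi), \]
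see Proposition~\ref{prop:maps}. Here $u$ is the rank of $\chi$ and $e_{\mathrm{orb}}$ is the orbifold Euler characteristic. Put
\[ M_{g,h}(P)=\sum_\chi P(e_1,\dots,e_h)\,m_{g,h}(\chi)\,q^{e_1}. \]
Taking adjoints gives $M_{g,h}=M_{h,g}$.

\begin{thm}\label{thm:all g}
Let $1\leq g\leq h$ and let $P$ be homogeneous of degree $n$. Then $M_{g,h}(P)\in\QMod_{2gh+2n}$ and
\[ \frac{d}{dG_2}M_{g,h}(P)=\delta_{g=h}\,M_{g-1,h}(e_{g-1}P)+M_{g,h}(\CL_{g,h}P). \]
For $h\geq2g$ the series $M_{g,h}(1)$ equals the absolutely convergent sum \eqref{poincare} over binary forms of degree $g$.
\end{thm}

\subsection{Remaining cases}
Theorem~\ref{thm:formula} and \cite{Ob} together determine the tautological projection of the quotient invariants in every genus for all $h\geq4$. We do not evaluate the invariants with $h=3$ and $g\geq4$. These involve the higher genus curve counts of a fixed abelian threefold studied in \cite{BOPY}. For $h\geq4$ we prove nothing about the non-tautological part of the invariants.

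\section{Preliminaries on symplectic groups}
\subsection{Definitions}
Let $V_n=\BZ^{2n}$ with its standard symplectic form $\omega$, let $\Gamma_n=\Sp(V_n)$, and let $\e(x)=e^{2\pi ix}$. A subscript on a group denotes a stabilizer. For a lattice $L$ in a symplectic $\BQ$-vector space, $\Pf(L)$ is the absolute value of the Pfaffian of its Gram matrix. For a non-degenerate subspace $W\subset V_n\otimes\BQ$ we put $\Pf(W)=\Pf(W\cap V_n)$.

Let $W$ be a symplectic $\BQ$-vector space of dimension $2j$ and let $J(W)$ be its space of self-adjoint endomorphisms. The map $x\mapsto\omega(x\,\cdot,\cdot)$ identifies $J(W)$ with the space of alternating forms. The usual characteristic polynomial of $x$ is the square of a polynomial $\chi_x=t^j-e_1t^{j-1}+\dots+(-1)^je_j$. \emph{Trace, determinant, rank and eigenvalues always refer to $\chi_x$}, so that $\tr x=e_1$ and $\det x=e_j$. We write $\tr(xy)$ for half of the usual trace of $xy$. The lattice of integral alternating forms on a lattice $L\subset W$ is dual under $\tr(xy)$ to the corresponding lattice for the dual lattice $L^*$.

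We call $x$ \emph{real} if it is diagonalizable over $\BR$. We write $x\geq0$ if moreover its eigenvalues are non-negative. Real elements with the same $\chi_x$ are conjugate under $\Sp(W)$.

\subsection{Volumes}
We say that a $\BQ$-group $G$ is \emph{of symplectic type} if it is a product of groups $\mathrm{Res}_{K/\BQ}\Sp_{2m}$ with $K$ totally real. The centralizer of a real element is an example. The symmetric domain $D$ of $G$ is a product of Siegel spaces $\BH_m$. Its compact dual $\check D$ is a product of Lagrangian Grassmannians $\LG_m$, and has Euler characteristic $2^r$ where $r$ is the absolute rank of $G$. For an arithmetic subgroup $\Gamma$ we define the signed volume
\[ \vol(\Gamma)=2^{-r}\,e_{\mathrm{orb}}([\Gamma\backslash D]). \]
It is multiplicative in extensions and is multiplied by the index on passing to a subgroup. By \cite{Ha},
\begin{equation}\label{harder}
v_n:=\vol(\Gamma_n)=\prod_{a=1}^n\frac{\zeta(1-2a)}2,\qquad \vol(\SL_2(\CO_K))=\frac{\zeta_K(-1)}{2^{[K:\BQ]}}.
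\end{equation}

Integrals over $\overline{\Gamma\backslash D}$ are taken on a smooth toroidal compactification of a neat cover and divided by the degree of the cover. Hodge bundles are extended canonically, which agrees with the extension by semi-abelian reduction \cite{FC}. On $\LG_m$ the Hodge bundle $\BE_m$ is the tautological subbundle. For a polynomial $Q$ in the Chern classes of the Hodge bundles of the factors of $D$, Hirzebruch-Mumford proportionality \cite{Mu} states that
\begin{equation}\label{HM}
\int_{\overline{\Gamma\backslash D}}Q=\vol(\Gamma)\int_{\check D}Q.
\end{equation}
The constant here is found by applying the theorem to the logarithmic tangent bundle. We also use three facts on the top Chern class of the Hodge bundle of an abelian scheme of positive dimension. It vanishes rationally, its extension to a compactification has square zero \cite{vdG}, and this extension vanishes on every subvariety along which the abelian scheme degenerates \cite{CMOP}.

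The next lemma is a form of Siegel's mass formula.

\begin{lemma}\label{lem:mass}
Let $H\subset G$ be groups of symplectic type and $Y=G/H$. There is a real multiple $dy$ of the invariant measure on $Y(\BA_f)$ with the following property. For every compact open subgroup $U\subset G(\BA_f)$, with $\Gamma=G(\BQ)\cap U$, and every $U$-invariant integrable function $\phi$,
\[ \sum_{y\in\Gamma\backslash Y(\BQ)}\vol(\Gamma_y)\,\phi(y)=\vol(\Gamma)\int_{Y(\BA_f)}\phi\,dy. \]
\end{lemma}
\begin{proof}
Since $H$ is connected with trivial first Galois cohomology, $G(\BQ)$ is transitive on $Y(\BQ)$ and $G(\BA_f)$ on $Y(\BA_f)$. Strong approximation for $G$ and $H$ gives $\Gamma\backslash Y(\BQ)=U\backslash Y(\BA_f)$. For fixed Haar measures it also shows that $\vol(\Gamma)\meas(U)$ and $\vol(\Gamma_y)\meas(U_y)$ do not depend on $U$ and $y$. Finally, the orbit $Uy$ has measure $\meas(U)/\meas(U_y)$.
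\end{proof}

\subsection{Divisor sums}
Let $T$ be an integral alternating form with non-zero elementary divisors $\delta_1|\cdots|\delta_u$, where each hyperbolic block is counted once. Let $\mathfrak o_p$ be the ring of integers of the unramified quadratic extension of $\BQ_p$ and let $M_p=\bigoplus_a\mathfrak o_p/\delta_a\mathfrak o_p$. Define
\[ \sigma_s(T)=\prod_p\ \sum_{N\subset M_p}p^{\,s\cdot\len(M_p/N)}, \]
where $N$ runs over $\mathfrak o_p$-submodules. For $u=1$ this is the classical $\sigma_s(\delta_1)$. Duality of finite modules gives
\begin{equation}\label{sigma FE}
\sigma_s(T)=(\delta_1\cdots\delta_u)^s\,\sigma_{-s}(T).
\end{equation}

For a rational alternating form $x$ on a lattice, let $\nu(x)$ be the product of the denominators of its elementary divisors. The Siegel series of $T\in\Alt_{2j}(\BZ)$ is
\[ b_j(T,z)=\sum_{x\in\Alt_{2j}(\BQ)/\Alt_{2j}(\BZ)}\nu(x)^{-z}\,\e\Big(\sum_{a<b}x_{ab}T_{ab}\Big),\qquad \mathrm{Re}\,z\gg0. \]
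The following three statements are proved in Appendix~\ref{app}.

\begin{prop}\label{prop:siegel}
Let $m=j-u$ and $r=z-2j+1$. Then, Euler factor by Euler factor,
\[ b_j(T,z)=\sigma_{2m-r}(T)\ \prod_{c=0}^{m-1}\zeta(r-2c)\ \prod_{a=0}^{j-1}\zeta(z-2a)^{-1}. \]
If $m=0$ and $h\geq j$, the Euler factor at $p$, evaluated at $z=2h$, is the local density of representations of $T$ by $V_h\otimes\BZ_p$.
\end{prop}

\begin{lemma}\label{lem:closed}
For $u=2$ and $u=3$ respectively,
\begin{align}
\sigma_s(T)&=\sum_{\ell\mid\delta_1}\ \sum_{a\,:\ \ell^2a\,\mid\,\delta_1\delta_2}\ell^{s+2}a^s,\label{rank2}\\
\sigma_s(T)&=\sum_{\ell\mid\delta_1}\ \sum_{\substack{a\,:\ \ell^2a\,\mid\,\delta_1\delta_2\\ \ell^3a^2\,\mid\,\delta_1\delta_2\delta_3}}\ell^{s+4}a^{s+2}\,\sigma_s\Big(\frac{\delta_1\delta_2\delta_3}{\ell^2a^2}\Big).\label{rank3}
\end{align}
\end{lemma}

Let $\Gamma=\Gamma_g$ and let $\alpha$ be a real self-adjoint endomorphism of $V_g$ of rank $u\leq j\leq g$. Define
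\[ D_j(\alpha,t)=\sum_W\vol(\Gamma_{\alpha,W})\Pf(W)^{-t}, \]
where $W$ runs over the $\Gamma_\alpha$-orbits of non-degenerate subspaces of dimension $2j$ containing the image of $\alpha$.

\begin{lemma}\label{lem:D}
Let $m'=\min(j-u,g-j)$. Then
\[ D_j(\alpha,t)=\vol(\Gamma_\alpha)\,R(t)\prod_{a=0}^{m'-1}\zeta\big(t-2(g-u)+1+2a\big). \]
Here $R$ is holomorphic for $\mathrm{Re}\,t>2m'$, and $R(t)=O(|e_u(\alpha)|^C)$ with constants independent of $\alpha$ and locally uniform in $t$. For $\alpha=0$ one has $R(t)=v_jv_{g-j}\prod_{a<m'}\zeta(t-1-2a)^{-1}$.
\end{lemma}

\section{Homomorphism cycles and Gromov-Witten theory}
\subsection{The space of homomorphisms}
An element $\varphi\in\Hom(V_g,V_h)$ defines the section $(v,w)\mapsto\omega(\varphi v,w)$ of $\BE_g^\vee\otimes\BE_h^\vee$ over $\LG_g\times\LG_h$. The section vanishes where $\varphi(\BE_g)\subset\BE_h$, or equivalently where $\varphi^\dagger(\BE_h)\subset\BE_g$. Suppose it vanishes at a point of $\BH_g\times\BH_h$. Then $\varphi^\dagger$ is the Hermitian adjoint of $\varphi$, so $\alpha=\varphi^\dagger\varphi$ satisfies
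\[ \alpha\geq0,\qquad\ker\alpha=\ker\varphi. \]
We call $\varphi$ \emph{effective} if these two conditions hold.

Let $\varphi$ be effective, let $u$ be the rank of $\alpha$, and let $V_\lambda$ be its eigenspaces for $\lambda>0$. There are orthogonal decompositions
\[ V_g\otimes\BR=\ker\varphi\oplus\bigoplus_\lambda V_\lambda,\qquad V_h\otimes\BR=\ker\varphi^\dagger\oplus\bigoplus_\lambda\varphi(V_\lambda). \]
On the zero scheme of the section, $\BE_g$ is stable under $\varphi^\dagger\varphi$ and $\BE_h$ under $\varphi\varphi^\dagger$, so both split accordingly. Hence the zero scheme is the product of the Lagrangian Grassmannians of $\ker\varphi$, $\ker\varphi^\dagger$ and the $V_\lambda$. This is the compact dual $\check D_\varphi$ of the domain $D_\varphi$ of the stabilizer of $\varphi$ in $\Sp_{2g}\times\Sp_{2h}$. The stabilizer is of symplectic type and has rank $g+h-u$. Therefore
\[ \Maps_\chi=\bigsqcup_\varphi\,[\Gamma_\varphi\backslash D_\varphi],\qquad m_{g,h}(\chi)=\sum_\varphi\vol(\Gamma_\varphi), \]
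where $\varphi$ runs over the finitely many $\Gamma_g\times\Gamma_h$-orbits of effective elements with $\chi_{\varphi\varphi^\dagger}=\chi$.

\begin{lemma}\label{lem:M}
For all $g,h$,
\[ M_{g,h}(P)=\sum_\alpha\vol(\Gamma_{g,\alpha})\,v_{h-u}\,\sigma_{2h-2u+1}(\alpha)\,P(\alpha)\,q^{\tr\alpha}. \]
The sum runs over the $\Gamma_g$-orbits of self-adjoint endomorphisms $\alpha\geq0$ of $V_g$ of rank $u\leq h$.
\end{lemma}
\begin{proof}
Let $T$ be the form induced by $\alpha$ on $L=V_g/\ker\alpha$. Effective $\varphi$ with $\varphi^\dagger\varphi=\alpha$ are the same as isometric embeddings $(L,T)\to V_h$. By multiplicativity of the volume, it suffices to show that the sum of $\vol(\Gamma_{h,\varphi})$ over their $\Gamma_h$-orbits is $v_{h-u}\sigma_{2h-2u+1}(T)$.

Apply Lemma~\ref{lem:mass} to the variety $\Sp_{2h}/\Sp_{2h-2u}$ of isometric embeddings of $L\otimes\BQ$. Use the gauge form $d\varphi/d(\varphi^*\omega)$ defined by a self-dual lattice $L_1\supset L$. Passing from $L_1$ to $L$ rescales $d\varphi$ by $\Pf(L)^{2h}$ and $d(\varphi^*\omega)$ by $\Pf(L)^{2u-1}$. So the sum is $\Pf(L)^{2h-2u+1}b_u(T,2h)$ times a constant independent of $L$. For $L=L_1$ the sum is $v_{h-u}$. Now use Proposition~\ref{prop:siegel} and \eqref{sigma FE}.
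\end{proof}

\subsection{Virtual classes}
Let $B$ be the image of the universal homomorphism $A\to X$. Let $A'$ be the identity component of its kernel and $X'$ the complement of $B$ in $X$. We write $T_A,T_B,\dots$ for the bundles of Lie algebras, and $T_B=\bigoplus T_\lambda$ for the eigenbundles. The stack $\Maps_\chi$ is smooth, with tangent bundle $\bigoplus\Sym^2T_\lambda\oplus\Sym^2T_{A'}\oplus\Sym^2T_{X'}$. Subtracting its normal bundle in $\CA_g\times\CA_h$ from $T_A\otimes T_X$ gives the excess bundle, so
\begin{equation}\label{maps vir}
[\Maps_\chi]^{\vir}=e(T_{A'}\otimes T_{X'})\ e\Big(\bigoplus_\lambda\wedge^2T_\lambda\Big)\cap[\Maps_\chi].
\end{equation}
The same formula defines a class $[\overline{\Maps}_\chi]^{\vir}$ on a toroidal compactification. For $g\leq h$ put
\[ \Lambda_{g,h}=\frac{(-1)^{gh-g(g+1)/2}}{v_h}\,\lambda_{h-1}\cdots\lambda_{h-g}. \]

\begin{prop}\label{prop:maps}
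For every polynomial $Q$ in the Chern classes of $\BE_g$ and $\BE_h$,
\[ \int_{[\overline{\Maps}_\chi]^{\vir}}Q=m_{g,h}(\chi)\int_{\LG_g\times\LG_h}e(\BE_g^\vee\otimes\BE_h^\vee)\,Q. \]
If $g\leq h$ and $Q$ involves only $\BE_h$, then
\[ \int_{[\overline{\Maps}_\chi]^{\vir}}\lambda_hQ=m_{g,h}(\chi)\int_{\overline{\CA}_h}\Lambda_{g,h}\,\lambda_hQ. \]
\end{prop}
\begin{proof}
The first formula follows from \eqref{HM} on each component and the excess intersection formula for $\check D_\varphi\subset\LG_g\times\LG_h$.

For the second we integrate over $\LG_g$. Its class in the Grassmannian $\mathrm{Gr}(g,2g)$ is $e(\wedge^2\BE_g^\vee)$, the Schubert class of $(g-1,\dots,1)$. So the Schur polynomial of $\BE_g^\vee$ indexed by $(g,\dots,1)$ has integral $1$ over $\LG_g$, and all others have integral $0$. By the dual Cauchy identity, $e(\BE_g^\vee\otimes\BE_h^\vee)$ therefore pushes forward to $\det\big(c_{h-2a+b}(\BE_h^\vee)\big)_{1\leq a,b\leq g}$. The relation $c(\BE_h)c(\BE_h^\vee)=1$ implies $\lambda_h\cdots\lambda_{i+1}\cdot\lambda_b=0$ for $b>i$. Hence only the diagonal term of the determinant survives multiplication by $\lambda_h$. Now apply \eqref{HM} to $\CA_h$.
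\end{proof}

\subsection{Comparison with stable maps}
Let $d_2=1$ and $d_3=2$ be the degrees of the Torelli maps of stacks $M_g^{\ct}\to\CA_g$.

\begin{prop}\label{prop:GW}
For $g\in\{2,3\}$, $h\geq g$ and every $\chi$,
\[ \taut N_{g,\chi}^{\CA_h}=d_g\,m_{g,h}(\chi)\,\Lambda_{g,h}. \]
\end{prop}
\begin{proof}
We use the following consequence of Siebert's formula \cite{Si}, as in \cite[Section 5.4]{Ob}. Suppose two perfect obstruction theories on a stack have virtual tangent classes $T$ and $T-E$ for a vector bundle $E$. Then the second virtual class is $e(E)$ times the first.

\emph{Step 1.} Let $\CM=\Mbar_{g,1}(\pi,\chi)^0$ and let $u$ be the rank of $\chi$. Abelian varieties contain no rational curves, so the domain $(C,p)$ of every map is stable. If $\BE_C$ is its Hodge bundle, the virtual tangent class of $\CM$ is
\[ T_{\Mbar_{g,1}}+\Sym^2T_X-\BE_C^\vee\otimes T_X. \]
By \cite[Section 5.4]{Ob} the universal map generates an abelian subscheme $B\subset X$ of dimension $u$. Moreover $\CM$ is open in the space of pointed maps to $B$ over the smooth stack of pairs $(X,B)$. This gives a second virtual class $[\CM]'$, with virtual tangent class
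\[ T'=T_{\Mbar_{g,1}}+\Sym^2T_B+\Sym^2T_{X'}-\BE_C^\vee\otimes T_B. \]
Pullback of forms embeds $T_B^\vee$ in $\BE_C$. Let $F$ be the quotient, a vector bundle of rank $g-u$. Comparing the two tangent classes gives
\begin{equation}\label{step1}
[\CM]^{\vir}=e(F^\vee\otimes T_{X'})\cap[\CM]'.
\end{equation}

\emph{Step 2.} Let $\CM^{\ct}\subset\CM$ be the locus where $C$ has compact type. The Euler class in \eqref{step1} kills every cycle supported outside $\CM^{\ct}$. Indeed, on a finite cover of such a subvariety, the residue at a non-separating node is a surjection $F\to\CO$. Thus $u<g\leq h$, and the Euler class is divisible by $c_{h-u}(T_{X'})=0$. So \eqref{step1} depends only on the restriction of $[\CM]'$ to $\CM^{\ct}$.

\emph{Step 3.} Pointed maps from a curve of compact type to $X$ correspond to homomorphisms $\varphi$ from its Jacobian $A$. The curve class corresponds to the endomorphism $\varphi\varphi^\dagger$. Hence
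\[ \CM^{\ct}=M_{g,1}^{\ct}\times_{\CA_g}\Maps_\chi, \]
and the projection $\epsilon:\CM^{\ct}\to\Maps_\chi$ is proper. The refined pullback $\Tor^![\Maps_\chi]$ along $\Tor:M^{\ct}_{g,1}\to\CA_g$ is a virtual class with tangent class
\[ T_{\Mbar_{g,1}}+T_{\Maps_\chi}-\Sym^2T_A=T'+\bigoplus_\lambda\wedge^2T_\lambda. \]
So $[\CM]'$ restricts to $e(\bigoplus\wedge^2T_\lambda)\cap\Tor^![\Maps_\chi]$. Since $\Tor_*\psi_1=(2g-2)d_g[\CA_g]$, we obtain
\begin{equation}\label{step3}
\epsilon_*\big(\psi_1\cap[\CM]'|_{\CM^{\ct}}\big)=(2g-2)\,d_g\ e\Big(\bigoplus_\lambda\wedge^2T_\lambda\Big)\cap[\Maps_\chi].
\end{equation}

\emph{Step 4.} Fix a polynomial $Q$ in the Chern classes of $\BE_h$. For a cycle $S$ on $\Maps_\chi$ put
\[ I(S)=\int_{\overline S}e(T_{A'}\otimes T_{X'})\,\lambda_hQ. \]
Up to sign $\lambda_h=e(T_B)e(T_{X'})$. If $u<g$, then $e(T_{X'})^2=0$, and $e(T_{A'}\otimes T_{X'})$ is divisible by $e(T_{A'})$ modulo $e(T_{X'})$. So in all cases the integrand is divisible by the top Hodge class of $B\times A'\times X'$. This abelian scheme degenerates along the whole boundary. Hence $I$ respects rational equivalence on $\Maps_\chi$.

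Now let $S\subset\CM^{\ct}$ be a subvariety with closure $S_1$ in $\CM$. The pairing of $\rho_*(e(F^\vee\otimes T_{X'})\cap[S_1])$ with $\lambda_hQ$ can be computed on a normal compactification of an alteration of $S_1$ which maps to $\Mbar_{g,1}$, $\overline{\CA}_h$ and $\overline{\Maps}_\chi$. The isogeny between $A$ and $B\times A'$ extends there to the semi-abelian schemes \cite[I.2.7]{FC}. So $F^\vee$ is the restriction of the extension of $T_{A'}$, and the pairing equals $I(\epsilon_*S)$.

By Step 2, \eqref{step3} and \eqref{maps vir}, the pairing of $N_{g,\chi}^{\CA_h}$ with $\lambda_hQ$ is thus $d_g\int_{[\overline{\Maps}_\chi]^{\vir}}\lambda_hQ$. Proposition~\ref{prop:maps} finishes the proof.
\end{proof}

\section{A summation formula}
\subsection{Formula}
Let $\CJ_j$ be the space of Hermitian $j\times j$ matrices over the Hamilton quaternions, and let $\CK_j$ be the compact symplectic group, acting by conjugation. If $\dim W=2j$, then $(\CK_j,\CJ_j)$ and $(\Sp(W),J(W))$ have the same complexification. The quadratic form $\tr x^2$ is definite on $\CJ_j$, but indefinite on $J(W)$ for $j \geq 2$. We show that the real orbits in $J(W)$, weighted by volume, nevertheless satisfy Poisson summation for the Fourier transform on $\CJ_j$.

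Let $\Phi$ be a $\CK_j$-invariant function on $\CJ_j$. For real $x\in J(W)$ we write $\Phi(x)$ for its value at a diagonal matrix with the eigenvalues of $x$. Let $\widehat\Phi(y)=\int\Phi(x)\e(-\tr xy)\,dx$ for the self-dual measure.

Let $\phi$ be a function on $J(W)$ which is supported on a lattice and periodic under a lattice $\Lambda$. Put $\widehat\phi(y)=\mathrm{covol}(\Lambda)^{-1}\sum_{x\bmod\Lambda}\phi(x)\e(\tr xy)$ for $y$ in the dual of $\Lambda$, and $\widehat\phi(y)=0$ otherwise.

\begin{prop}\label{prop:poisson}
Let $\Gamma\subset\Sp(W)$ be an arithmetic subgroup.
\begin{enumerate}
\item[(i)] There are a norm on $J(W)\otimes\BR$ and a constant $C$ such that for all real $x$ and all $t>0$,
\[ |\vol(\Gamma_x)|\,e^{-\pi t\tr x^2}\leq C\sum_{x'\in\Gamma x}e^{-t\|x'\|^2}. \]
\item[(ii)] If $\phi$ is $\Gamma$-invariant and $\Phi$ is a $\CK_j$-invariant Schwartz function, then
\[ \sum_x\vol(\Gamma_x)\,\phi(x)\Phi(x)=(-1)^{j(j-1)/2}\sum_y\vol(\Gamma_y)\,\widehat\phi(y)\widehat\Phi(y), \]
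where both sums run over the $\Gamma$-orbits of real elements of $J(W)$.
\end{enumerate}
\end{prop}

Taking $t=R^{-2}$ in (i) gives, for an invariant lattice $\Lambda$ and $R\geq1$,
\begin{equation}\label{growth}
\sum_{x\in\Gamma\backslash\Lambda\text{ real},\ \tr x^2\leq R^2}|\vol(\Gamma_x)|=O(R^{\dim\CJ_j}).
\end{equation}

\subsection{Proof of Proposition~\ref{prop:poisson}}
Passing to a subgroup of finite index multiplies both sides of (ii) by the index, and only changes $C$ in (i). So we may assume that $\Gamma$ is neat and contained in $\Gamma_j$. The class $\lambda_j$ vanishes on each boundary component of $\overline{\Gamma\backslash\BH_j}$, hence in the cohomology of their union \cite[8.2.7]{De}. It is therefore represented by a closed form $\eta$ with compact support in $\Gamma\backslash\BH_j$.

At a point of $\BH_j$ write $J(W)\otimes\BR=J^+\oplus J^-$, according to whether $x$ commutes or anticommutes with the complex structure. The form $\tr x^2$ is positive on $J^+$ and negative on $J^-$. The bundle $J^-$ is the real bundle underlying $\wedge^2\BE_j^\vee$. The projection of $x$ to it is the holomorphic section $s_x=\omega(x\,\cdot,\cdot)|_{\BE_j}$.

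Let $\KM(x)$ be the pullback to $\BH_j$ of the Kudla-Millson form of the quadratic space $J(W)\otimes\BR$. It is an invariant Schwartz function of $x$ with values in closed forms of degree $j(j-1)$. We need two of its properties.
\begin{enumerate}
\item[(a)] By its definition \cite{KM}, its components at each point are Hermite functions of degree $j(j-1)$ on $J^+$ times the Gaussian on $J^-$. So its Fourier transform is $(-1)^{j(j-1)/2}\KM$.
\item[(b)] Up to a non-zero constant, which we absorb, $\KM(x)=e^{-\pi\tr x^2}s_x^*U$. Here $U$ is the Mathai-Quillen Thom form of $J^-$ \cite{Br}.
\end{enumerate}
Let $\mathsf D$ be an invariant differential operator with polynomial coefficients on $J(W)\otimes\BC$, and let $t>0$. We claim that
\begin{equation}\label{orbit}
\int_{\Gamma\backslash\BH_j}\eta\wedge\sum_{x'\in\Gamma x}(\mathsf D\KM)(tx')=
\begin{cases}(-1)^j\vol(\Gamma_x)\,(\mathsf De^{-\pi\tr x^2})(tx)&\text{if $x$ is real,}\\0&\text{otherwise.}\end{cases}
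\end{equation}

First let $\mathsf D=1$. The positive definite majorant of $x'$ is $\tr x^2+2|s_{x'}|^2$. So the sum $\sum_{x'}s_{tx'}^*U$ converges with all derivatives on compact sets, and $s_x$ is a proper map from $\Gamma_x\backslash\BH_j$ to the total space of $J^-$ over $\Gamma\backslash\BH_j$. The sum therefore represents the pushforward of the Euler class of $\wedge^2\BE_j^\vee$, localized at the zeros of $s_x$.

If $s_x$ has a zero, then $x$ is Hermitian and hence real. For real $x$ the zero scheme is the locus where $\BE_j$ is stable under $x$. This is the domain $D_x$ of the centralizer. On it $\BE_j^\vee=\bigoplus T_\lambda$, and the excess bundle is $\bigoplus\wedge^2T_\lambda$. For a bundle $T$ of rank $m$ we have $e(\Sym^2T)=2^me(T)e(\wedge^2T)$. So by \eqref{HM},
\[
\int_{\overline{\Gamma_x\backslash D_x}}\lambda_j\ e\Big(\bigoplus\wedge^2T_\lambda\Big)=(-2)^{-j}\vol(\Gamma_x)\int_{\check D_x}e(T_{\check D_x})=(-1)^j\vol(\Gamma_x).
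\]
This proves \eqref{orbit} for $\mathsf D=1$.

In general write $\mathsf D\circ e^{-\pi\tr x^2}=e^{-\pi\tr x^2}(\mathsf D_0+\sum_w\mathsf D_w\partial_w)$. Here $\mathsf D_0$ is a polynomial, $w$ runs over a basis of $J(W)$, and the tensor $\sum\mathsf D_w\otimes w$ is invariant. The pullback $s^*U$ to $(J(W)\otimes\BR)\times\BH_j$ is closed. So Cartan's formula gives $\partial_w(s_x^*U)=d(\iota_ws^*U)$ on $\{x\}\times\BH_j$. Thus $\mathsf D\KM-\mathsf D_0\KM$ is the differential of an invariant Schwartz form. Its sum over $\Gamma x$ is exact on $\Gamma\backslash\BH_j$ and pairs to zero with $\eta$. This proves \eqref{orbit}.

Part (i) follows from \eqref{orbit} with $\mathsf D=1$ by estimating the integrand on the support of $\eta$.

For (ii), let $P$ be an invariant polynomial. By (a), the Fourier transform of $P\KM$ is $(-1)^{j(j-1)/2}P(\frac{i}{2\pi}\partial)\KM$. Apply ordinary Poisson summation on $J(W)$ to $\phi\cdot P\KM$, integrate against $\eta$, and use \eqref{orbit} on both sides. On $\CJ_j$ the Fourier transform of $\Phi=Pe^{-\pi\tr x^2}$ is $P(\frac{i}{2\pi}\partial)e^{-\pi\tr x^2}$, so we obtain (ii) for this $\Phi$. Such functions are dense among invariant Schwartz functions. Both sides of (ii) are continuous in $\Phi$ by \eqref{growth}. \qed

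\section{Modular forms and sums over binary forms}
Fix $1\leq g\leq h$ and put $V=V_g$, $\Gamma=\Gamma_g$, $k=2h$ and $z=k+2s$. We prove Theorem~\ref{thm:all g} by Hecke summation.

\subsection{An Eisenstein series}
Let $\Xi$ be the set of pairs $\xi=(W,x)$, where $W\subset V\otimes\BQ$ is a non-degenerate subspace and $x\in J(W)$ is real. We regard $\xi$ as an operator with eigenvalue $\infty$ on $W^\perp$. If $\dim W=2j$, put
\[ f_\xi(t_1,t_2)=\nu(x)\Pf(W)\,t_2^{g-j}\det(t_1+t_2x), \]
where $\nu(x)$ is taken with respect to the lattice $L=W\cap V$.

\begin{lemma}\label{lem:equiv}
The form $f_\xi$ is integral. The group $\SL_2(\BZ)$ acts on $\Xi$, the action commutes with $\Gamma$, and $\xi\mapsto\pm f_\xi$ is equivariant.
\end{lemma}
\begin{proof}
The pair $\xi$ is determined by the lattice
\[ N_\xi=\{(v,v')\in V\oplus V:\ v\in W,\ v'-xv\in W^\perp\}. \]
The action of $\SL_2(\BZ)$ on $V\otimes\BZ^2$ permutes these lattices. It preserves the eigenspaces of $\xi$ and moves the eigenvalues by M\"obius transformations. It now suffices to show that the map $N_\xi\to V$, $(v,v')\mapsto t_1v+t_2v'$, has determinant $\pm f_\xi^2$.

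The sublattice $v=0$ is $V\cap W^\perp$ and contributes $t_2^{2g-2j}$. The quotient of $V$ by $V\cap W^\perp$ is $L^*$. The quotient of $N_\xi$ is $\{v\in L:xv\in L^*\}$, which has index $\nu(x)^2\Pf(W)^2$ in $L^*$. The induced map is $t_1+t_2x$.
\end{proof}

Let $Z=X+iY$ with $X,Y\in\CJ_g$ and $Y>0$. For a real form $f=\prod_{i=1}^g(a_it_1+b_it_2)$, define $f(Z)^2$ as the ordinary determinant of $\mathrm{diag}(a_i)Z+\mathrm{diag}(b_i)$, viewed as a complex matrix of size $2g$. Reordering the factors amounts to conjugating $Z$ by an element of $\CK_g$. With $Z_j$ the upper left block of size $j$, we have
\[ f_\xi(Z)=\pm\nu(x)\Pf(W)\det(Z_j+x). \]
For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\BZ)$ and $\gamma Z=(aZ+b)(cZ+d)^{-1}$, the definition gives $f(\gamma Z)\det(cZ+d)=\pm(f\circ\gamma)(Z)$. Define
\[
\CE(Z,s)=\det(Y)^s\sum_{\xi\in\Gamma\backslash\Xi}\vol(\Gamma_\xi)\int_{\CK_g}f_\xi(\kappa Z\kappa^*)^{-k}\,|f_\xi(\kappa Z\kappa^*)|^{-2s}\,d\kappa,
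\]
where $d\kappa$ has total mass one.

\begin{lemma}\label{lem:conv}
The series converges absolutely for $\mathrm{Re}\,z>4g-2$, and
\begin{equation}\label{modular}
\CE(\gamma Z,s)=\det(cZ+d)^k\,\CE(Z,s).
\end{equation}
\end{lemma}
\begin{proof}
The transformation law follows from Lemma~\ref{lem:equiv}. For convergence, note that one of the integers $0,\dots,g$ has distance at least $\frac12$ from all eigenvalues of $\xi$. So one of $g+1$ fixed elements of $\SL_2(\BZ)$ moves all eigenvalues into $[-2,2]$. For such $\xi$ we have $|f_\xi(Z)|\geq\nu(x)\det Y$. By Proposition~\ref{prop:poisson}(i), their contribution is bounded by a multiple of $\sum_{x}\nu(x)^{-\mathrm{Re}\,z}e^{-\|x\|^2}$, summed over $J(V\otimes\BQ)$. This is bounded by a multiple of $b_g(0,\mathrm{Re}\,z)$, which converges for $\mathrm{Re}\,z>4g-2$ by Proposition~\ref{prop:siegel}.
\end{proof}

\subsection{Fourier expansion}
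For $Z$ of size $j$ and $\alpha\in\CJ_j$ let
\[ I_j(Z,\alpha,s)=\int_{\CJ_j}\det(Z+x)^{-k}\,|\det(Z+x)|^{-2s}\,\e(-\tr\alpha x)\,dx. \]

\begin{lemma}
For $\mathrm{Re}\,s\gg0$,
\begin{equation}\label{fourier}
\CE(Z,s)=\det(Y)^s\sum_{j=0}^g\sum_\alpha(-1)^{j(j-1)/2}D_j(\alpha,z-2j+1)\,b_j(\alpha,z)\int_{\CK_g}I_j\big((\kappa Z\kappa^*)_j,\alpha,s\big)\,d\kappa.
\end{equation}
Here $\alpha$ runs over the $\Gamma$-orbits of real self-adjoint endomorphisms of $V$ of rank at most $j$. In $b_j$ and $I_j$ we regard $\alpha$ as having size $j$, by discarding zero elementary divisors and zero eigenvalues.
\end{lemma}
\begin{proof}
Fix $W$. The group $\Gamma_W$ is an extension of an arithmetic subgroup of $\Sp(W)$ by one of $\Sp(W^\perp)$. So Proposition~\ref{prop:poisson} holds with the weights $\vol(\Gamma_{W,x})$. We apply it with $\phi=\nu^{-z}$, and with $\Phi$ the $\CK_g$-average of $\det(Z_j+x)^{-k}|\det(Z_j+x)|^{-2s}$.

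This is allowed for $\mathrm{Re}\,s\gg0$. Indeed, $\Phi$ and all its derivatives are $O(|x|^{-\mathrm{Re}\,z})$, and $\nu(x)$ is at least the denominator of $x$. So we may truncate $\Phi$ and $\phi$ and pass to the limit using \eqref{growth}.

The function $\phi$ is periodic under the integral alternating forms on $L=W\cap V$. This lattice has covolume $\Pf(W)^{1-2j}$. Its dual consists of the $\alpha\in J(W)$ with $\alpha L^*\subset L$, which are the self-adjoint endomorphisms of $V$ with image in $W$. On the dual, $\widehat\phi(\alpha)=\Pf(W)^{2j-1}b_j(\alpha,z)$. Summing over $W$ gives \eqref{fourier}.
\end{proof}

Put $\mathsf\Gamma_m(s)=\prod_{a<m}\Gamma(s-2a)$, a product of Euler gamma functions. Suppose $\alpha\in\CJ_j$ has $m$ zero and $n$ negative eigenvalues. Shimura \cite[Theorem 4.2 and (4.34.K)]{Sh} proves that
\begin{equation}\label{shimura}
I_j(Z,\alpha,s)=\frac{\mathsf\Gamma_m(z-2j+1)}{\mathsf\Gamma_{j-n}(k+s)\,\mathsf\Gamma_{m+n}(s)}\cdot(\text{an entire function of }s).
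\end{equation}
His estimate shows that, locally uniformly in $(Z,s)$, the entire function is $O(e^{-c|\alpha|}(1+\mu^{-C}))$ for some $c,C>0$. Here $\mu$ is the least absolute value of a non-zero eigenvalue of $\alpha$.

For $\alpha\geq0$ we need exact values. Put $C_j=(2\pi i)^{jk}(2\pi)^{-j(j-1)}/\mathsf\Gamma_j(k)$.

\begin{lemma}\label{lem:arch}
\textup{(i)} If $\alpha>0$, then $I_j(Z,\alpha,0)=C_j\det(\alpha)^{k-2j+1}\e(\tr\alpha Z)$.

\textup{(ii)} Let $k=2j$ and let $\alpha\geq0$ have $m\geq1$ zero eigenvalues. Then
\[
\lim_{s\to0}\ I_j(Z,\alpha,s)\prod_{c<m}\zeta(1+2s-2c)=C_j\,\e(\tr\alpha Z)\sum_{i=m}^jc_{m,i}\,[t^i]\det(\alpha+tY^{-1})
\]
for constants $c_{m,i}$ independent of $\alpha$ and $Z$, and $c_{1,1}=\frac1{8\pi}$.
\end{lemma}
\begin{proof}
Let $\mathsf R_s=(2\pi)^{-j(j-1)}\mathsf\Gamma_j(s)^{-1}\det(T)^{s-2j+1}\mathbf 1_{T>0}$ be the Riesz distribution on $\CJ_j$. It is entire in $s$ and has Laplace transform $\det^{-s}$. Moreover $\mathsf R_{-i}=\det(\partial)^i\delta_0$ for integers $i\geq0$ \cite[Chapter VII]{FK}. Write both factors of the integrand of $I_j$ as Laplace transforms. For $\alpha\geq0$ and $\mathrm{Re}\,s\gg0$ this gives
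\[
I_j(Z,\alpha,s)=C_j(s)\,\e(\tr\alpha Z)\,\big\langle \mathsf R_s,\ \det(\alpha+T)^{\beta}e^{-\tr ST}\big\rangle,\qquad \beta=k+s-2j+1,\quad S=4\pi Y,
\]
with $C_j(s)$ entire and $C_j(0)=C_j$. For $\alpha>0$ the test function is smooth on the closed cone, and (i) follows.

For (ii) let $\alpha=\mathrm{diag}(\alpha',0)$ with $\alpha'>0$. A unipotent change of variables fixing $\alpha$ reduces us to $S=\mathrm{diag}(S',S'')$. Substitute
\[ T=\begin{pmatrix}T'+vT''v^*&vT''\\T''v^*&T''\end{pmatrix}. \]
Then $\det T=\det T'\det T''$ and $\det(\alpha+T)=\det(\alpha'+T')\det T''$. The integral over $v$ is Gaussian and the one over $T''$ is a gamma integral. The pairing becomes
\[
\frac{\mathsf\Gamma_m(\beta+s)}{\mathsf\Gamma_m(s)}\det(S'')^{-\beta-s}\cdot\det(S')^{-2m}\big\langle \mathsf R_{s-2m},\ \det(\alpha'+T')^{\beta}e^{-\tr S'T'}\big\rangle,
\]
where the constant is fixed by the case of exponent $0$ in place of $\beta$.

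Now $\beta=1+s$. The quotient of gamma factors times the zeta factors has a finite limit at $s=0$, which equals $\frac12$ for $m=1$. The part after the dot tends to $\det(S')^{-2m}\det(S'-\partial)^{2m}\det\alpha'$. For $S'=1$ this is an invariant polynomial with leading term $\det\alpha'$ and degree at most one in each diagonal entry. So it is a linear combination of the $e_i(\alpha')$. By equivariance, for general $S'$ it is the same combination of the coefficients of $\det(\alpha'+tS'^{-1})$. Finally, $\det(\alpha+tS^{-1})=t^m\det(S'')^{-1}\det(\alpha'+tS'^{-1})$.
\end{proof}

\subsection{The value at $s=0$}
For $\alpha\in\CJ_g$ put $\e_\alpha(Z)=\int_{\CK_g}\e(\tr\alpha\kappa Z\kappa^*)\,d\kappa$.

\begin{prop}\label{prop:value}
The series $\CE(Z,s)$ continues meromorphically to $\mathrm{Re}\,s>-\frac12$ and is regular at $s=0$. We have $\CE(Z,0)=\sum_{i=0}^g\CE_i(Z,Y^{-1})$, where $\CE_i(Z,R)$ is holomorphic in $Z$ and a homogeneous polynomial of degree $i$ in $R$. Only $\alpha\geq0$ contribute, and with $u$ the rank of $\alpha$,
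\[ v_h\,\CE_0(Z)=\sum_{\alpha\geq0}\vol(\Gamma_\alpha)\,v_{h-u}\,\sigma_{2h-2u+1}(\alpha)\,\e_\alpha(Z). \]
If $h>g$, then $\CE_i=0$ for $i>0$. If $h=g$, then
\[ v_h\,\CE_1(Z,1)=\frac1{8\pi}\sum_{\alpha\geq0,\ u=g-1}\vol(\Gamma_\alpha)\,\sigma_1(\alpha)\,e_{g-1}(\alpha)\,\e_\alpha(Z). \]
\end{prop}
\begin{proof}
Put $r=z-2j+1$. For $\mathrm{Re}\,s>-\frac12$ we have $\mathrm{Re}\,r>2(g-j)$, so Lemma~\ref{lem:D} applies to every term of \eqref{fourier}. Apart from finitely many gamma and zeta factors, $D_j/\vol(\Gamma_\alpha)$ and $b_j$ grow polynomially in $\alpha$. The same holds for $\mu^{-1}$ in \eqref{shimura}, because $\chi_\alpha$ is integral. By \eqref{growth} and \eqref{shimura}, the series \eqref{fourier} therefore converges locally uniformly once these factors are taken out. This gives the continuation.

Consider a term where $\alpha$, as an element of $\CJ_j$, has $m$ zero and $n$ negative eigenvalues. At $s=0$ the number $r=2h-2j+1$ is odd and positive. The zeta factors of $D_j$ have even arguments, so $D_j$ is regular. The only possible poles come from the $m$ products $\Gamma(r-2c)\zeta(r-2c)$ with $0\leq c<m$. Each has at most a simple pole, and the one with $c=0$ is regular unless $j=h$. On the other hand $1/\mathsf\Gamma_{m+n}(s)$ vanishes to order $m+n$. So the term is regular at $s=0$. It vanishes there unless $n=0$ and either $m=0$ or $j=g=h$.

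The functional equation of $\zeta$ gives
\[ (-1)^{j(j-1)/2}\,C_j\prod_{a<j}\zeta(k-2a)^{-1}=\prod_{a<j}\frac{2}{\zeta(1-k+2a)}=\frac{v_{h-j}}{v_h}. \]
If $m=0$, then $W$ is the image of $\alpha$ and $D_j=\vol(\Gamma_\alpha)\Pf(W)^{-r}$. The elementary divisors of $\alpha$ have product $e_j(\alpha)/\Pf(W)$. So Lemma~\ref{lem:arch}(i), Proposition~\ref{prop:siegel} and \eqref{sigma FE} give the formula for $\CE_0$.

If $j=g=h$ and $m\geq1$, then $D_j=\vol(\Gamma_\alpha)$. Lemma~\ref{lem:arch}(ii) gives the terms $\CE_i$ with $i\geq1$, and only $m=1$ contributes to $\CE_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:all g}}
We view $P$ as an invariant polynomial on $\CJ_g$. Applying $P(\partial_U/2\pi i)$ to $\e_\alpha(\tau+U)$ at $U=0$ gives $P(\alpha)q^{\tr\alpha}$. By Lemma~\ref{lem:M}, the same operation sends $v_h\CE_0(\tau+U)$ to $M_{g,h}(P)$. For $h=g$ it sends $v_h\CE_1(\tau+U,1)$ to $\frac1{8\pi}M_{g,g-1}(e_{g-1}P)$.

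The coefficients of a polynomial in $Y^{-1}$ with holomorphic coefficients are unique. So at $s=0$ we may treat $Y^{-1}$ in \eqref{modular} as an independent variable. We have
\[ \mathrm{Im}(\gamma Z)^{-1}=(cZ+d)Y^{-1}(cZ+d)-2ic(cZ+d), \]
which becomes zero when $Y^{-1}$ is replaced by $2ic(cZ+d)^{-1}$. Put $w=c/(c\tau+d)$ and $Z=\tau+U(1-wU)^{-1}$. Then
\[
\CE_0\Big(\gamma\tau+\frac U{(c\tau+d)^2}\Big)=(c\tau+d)^{gk}\det(1-wU)^{-k}\sum_i\CE_i\big(\tau+U(1-wU)^{-1},\,2iw(1-wU)\big).
\]
Apply $P(\partial_U/2\pi i)$ at $U=0$. This shows that $(c\tau+d)^{-gk-2n}M_{g,h}(P)(\gamma\tau)$ is a polynomial in $w$. Its coefficients are convergent power series in $q$ and do not depend on $\gamma$. Hence $M_{g,h}(P)\in\QMod_{gk+2n}$, and the coefficient of $w$ is $-\frac1{4\pi i}\frac d{dG_2}M_{g,h}(P)$, see \cite[Section 5.3]{Za2}.

To first order in $w$, the right side multiplies $\e(\tr\alpha U)$ by $1+w(k\tr U+2\pi i\tr\alpha U^2)$ and adds $2iw\,\CE_1(\tau+U,1)$. Therefore
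\[ \frac d{dG_2}M_{g,h}(P)=\delta_{g=h}M_{g-1,h}(e_{g-1}P)-2M_{g,h}(\mathsf BP),\qquad \mathsf B=k\tr\partial+\tr(\alpha\,\partial^2), \]
where in $\mathsf B$ the derivatives act first.

It remains to see that $-2\mathsf B$ is $\CL_{g,h}$ with $e_i=0$ for $i>g$. Let $x_1,\dots,x_g$ be the eigenvalues. At a diagonal matrix, the second derivative of $P$ along each of the four unit vectors in position $(a,b)$ is $(\partial_a-\partial_b)P/(x_a-x_b)$. Thus
\[ \mathsf B=\sum_a(x_a\partial_a^2+k\partial_a)+2\sum_{a<b}\frac{x_a+x_b}{x_a-x_b}(\partial_a-\partial_b). \]
This gives $\mathsf Be_i=2(g-i+1)(h-i+1)e_{i-1}$, so the first order parts in the coordinates $e_i$ agree. With $E(t)=\sum e_it^i$ we have
\[ \sum_ax_a\,\partial_aE(t)\,\partial_aE(t')=\frac{tt'}{t-t'}\big(tE'(t)E(t')-t'E(t)E'(t')\big). \]
The coefficient of $t^it'^j$ is $\sum_{a<\min(i,j)}(i+j-1-2a)e_ae_{i+j-1-a}$, so the second order parts agree as well.

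Finally, if $h\geq2g$ then $s=0$ lies in the range of Lemma~\ref{lem:conv}. Setting $Z=\tau$ gives
\begin{equation}\label{poincare}
M_{g,h}(1)=v_h\sum_{\xi\in\Gamma\backslash\Xi}\frac{\vol(\Gamma_\xi)}{f_\xi(\tau,1)^{2h}}.
\end{equation}
\qed

\section{Genus $3$ Gromov-Witten invariants of $\CA_h$}
\subsection{Formula}
Now let $g=3$. Let $x^\#=x^2-e_1x+e_2$ be the adjugate of $x\in J(V\otimes\BQ)$. If $x$ has elementary divisors $\delta_1,\delta_2,\delta_3$, then $x^\#$ has elementary divisors $\delta_1\delta_2,\delta_1\delta_3,\delta_2\delta_3$. So $\nu(x)$ is the common denominator of $x$, $x^\#$ and $\det x$.

Let $f=(a,b,c,d)$ be integral with $a\neq0$. It follows that $f\in\BZ f_\xi$ if and only if $\xi=(V\otimes\BQ,x)$ with
\begin{equation}\label{cond}
f=a\det(t_1+t_2x),\qquad ax\text{ and }ax^\#\text{ integral}.
\end{equation}
The homomorphism $\vartheta\mapsto-x$ sends the basis of $R_f$ to $1,\ -ax,\ ax^\#-c$. So the integrality in \eqref{cond} says that $V$ is stable under $R_f$.

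\begin{prop}\label{prop:H}
For every non-zero integral binary cubic form $f$,
\[ \HH(f)=8\sum_{\xi\in\Gamma\backslash\Xi,\ f\in\BZ f_\xi}\vol(\Gamma_\xi). \]
\end{prop}

\subsection{A local lemma}
Let $K$ be an \'etale cubic algebra over $\BQ_p$ with maximal order $\CO_K$. Equip $K^2$ with the symplectic form $\mathrm{Tr}_{K/\BQ_p}\det(\cdot,\cdot)$ and let $H=\SL_2(K)$. The \emph{order} of a lattice $L\subset K^2$ is $\{a\in K:aL\subset L\}$.

\begin{lemma}\label{lem:local}
For every order $\CO\subset K$, the self-dual lattices with order $\CO$ form a single $H$-orbit. The stabilizer of such a lattice has measure $c_K\,\rho_p(\CO)\,[\CO_K:\CO]^{-3}$, with $c_K$ independent of $\CO$.
\end{lemma}
\begin{proof}
Let $\CO^\vee$ be the trace dual. The lattice $\CO\oplus\CO^\vee$ is self-dual with order $\CO$. Let $L$ be any such lattice. Then $\CO/p$ acts faithfully on $L/p$. Call $v\in L$ \emph{good} if the map $\CO/p\to L/p$, $a\mapsto av$, is injective. Equivalently, $v$ has zero annihilator and $L\cap Kv=\CO v$.

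\emph{Step 1: the proportion of good vectors is $\rho_p(\CO)$.} Suppose first that $\CO$ is Gorenstein. The module generated by $\det(L,L)$ has the order of $L$ as its dual. So it equals $\CO^\vee$, which is free of rank one. Working in each local factor of $\CO$, we find $v,w \in L$ such that $\det(v,w)$ generates $\CO^\vee$. Then $L=\CO v\oplus\CO w$. The good vectors are those which are non-zero modulo every maximal ideal, and the claim follows.

If $\CO$ is not Gorenstein, then $\CO/p=\BF_p[x,y]/(x,y)^2$. A non-zero element of the maximal ideal has square zero and defines a non-zero alternating form on $L/p=\BF_p^6$. Its matrix rank is even and at most $3$, hence $2$. So $x$, $y$ and $x+y$ are decomposable bivectors. Thus $x=w_0\wedge w_1$ and $y=w_0\wedge w_2$ with $w_0,w_1,w_2$ independent. A vector $v$ is good if and only if $xv$ and $yv$ are independent. This happens exactly when $\omega(w_0,v)\neq0$, so the proportion is $1-p^{-1}$.

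\emph{Step 2: the pairs $(L,v)$ with $v$ good form a single $H$-orbit.} We may assume $v=(1,0)$, with stabilizer the unipotent group $N\cong K$. By self-duality,
\[ L=\{(y+s(w),w):\ y\in\CO,\ w\in\CO^\vee\} \]
for a symmetric tensor $s\in K\otimes_{\BQ_p}K=\Hom(\CO^\vee,K)$, unique modulo $\CO\otimes\CO$. The lattice is stable under $\CO$ if and only if
\begin{equation}\label{stable}
(a\otimes1-1\otimes a)\,s\in\CO\otimes\CO\quad\text{for all }a\in\CO.
\end{equation}
The group $N$ acts by adding the tensors killed by all $a\otimes1-1\otimes a$.

Put $\bar K=K/\BQ_p$ and $\bar\CO=\CO/\BZ_p$. We claim that a symmetric $s$ which satisfies \eqref{stable} and maps to zero in $\bar K\otimes\bar K$ lies in $\CO\otimes\CO$. Indeed $s=1\otimes y+y\otimes1$ for some $y\in K$, and the left side of \eqref{stable} maps to $\bar a\otimes\bar y-\bar y\otimes\bar a$. As $\bar\CO$ has rank $2$, this forces $\bar y\in\bar\CO$. So we may assume $s=t\,(1\otimes1)$ with $t\in\BQ_p$, and then \eqref{stable} gives $t\in\BZ_p$.

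By the claim, $N$ maps injectively to the space of symmetric tensors in $\bar K\otimes\bar K$. Both have dimension $3$, so the map is an isomorphism. We can therefore move $s$ by $N$ so that its image is zero. The claim then gives $L=\CO\oplus\CO^\vee$.

\emph{Step 3.} The claim also shows that the stabilizer $N_L$ corresponds to the symmetric tensors in $\bar\CO\otimes\bar\CO$. Its measure is thus proportional to $[\CO_K:\CO]^{-3}$. The invariant measure on $H/N\subset K^2$ is the additive one, for which all self-dual lattices have the same measure. The good vectors form one $H_L$-orbit, so $\meas(H_L)/\meas(N_L)$ is proportional to $\rho_p(\CO)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:H}}
Both sides are $\SL_2(\BZ)$-invariant, so we may assume $a\neq0$ and use \eqref{cond}. If the discriminant is negative, there is no real $x$. If $f$ has a triple root, then $x$ is a scalar and the right side is $8v_3=1/362880$.

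If $f$ has a double root and a simple root, we may assume $f=(a,b,0,0)$ with $ab\neq0$. Then $x^\#=0$, and $ax$ is $b$ times the orthogonal projection to a non-degenerate plane $W$. This is integral if and only if $\Pf(W)$ divides $b$. By Lemma~\ref{lem:D}, $D_1(0,t)=v_1v_2\,\zeta(t-5)/\zeta(t-1)$. So the planes with $\Pf(W)=\delta$ have total volume $v_1v_2\,\delta^5\prod_{p|\delta}(1-p^{-4})$. Since $8v_1v_2=1/17280$, the claim follows.

Let the discriminant be positive and $K=R_f\otimes\BQ$. The $x$ with $f=a\det(t_1+t_2x)$ form the variety $\Sp_6/\mathrm{Res}_{K/\BQ}\SL_2$. We sort them by the order $\CO\supset R_f$ of $V$. By Lemma~\ref{lem:mass}, the total volume for a given $\CO$ is a constant times a product of local integrals. The integral at $p$ is proportional to $\sum_L\meas(H_L)^{-1}$, summed over the orbits of self-dual lattices with order $\CO\otimes\BZ_p$. By Lemma~\ref{lem:local}, the total volume for $\CO$ is therefore
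\[ [\CO_K:\CO]^3\prod_p\frac{\rho_p(\CO_K)}{\rho_p(\CO)} \]
times the one for $\CO_K$. For $\CO_K$ there is a single orbit. Its stabilizer is locally conjugate under $\mathrm{GL}_2$ to $\SL_2(\CO_K)$, so has volume $\zeta_K(-1)/8$ by \eqref{harder}. This gives \eqref{def H}. \qed

\subsection{Proof of Theorem~\ref{thm:formula}}
We first show that
\begin{equation}\label{M3}
M_{3,h}(P)=\frac{v_{h-3}}8\,\Lift^{(3)}_{2h}(G_{2h-4};P).
\end{equation}
Split the sum in Lemma~\ref{lem:M} by the rank $u$ of $\alpha$, and write $\sigma_{2h-5}(0)=\frac12\zeta(5-2h)=v_{h-2}/v_{h-3}$. For $u\in\{2,3\}$, Lemma~\ref{lem:closed} gives
\[
v_{h-u}\,\sigma_{2h-2u+1}(\alpha)=v_{h-3}\sum_{\ell,a}\ell^{2h-1}a^{2h-3}\,\sigma_{2h-5}\Big(\frac{\det\alpha}{\ell^2a^2}\Big).
\]
The sum runs over $\ell,a\geq1$ with $\ell\mid\alpha$, $\ell^2a\mid\alpha^\#$ and $\ell^3a^2\mid\det\alpha$. Put $x=\alpha/\ell a$. These conditions say that $f=a\det(t_1+t_2x)=(a,b,c,d)$ is integral and that \eqref{cond} holds. We have
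\[ (e_1,e_2,e_3)(\alpha)=(\ell b,\ \ell^2ac,\ \ell^3a^2d). \]
A real $\alpha$ is non-negative of rank at least $2$ exactly when $b,c\geq1$ and $d\geq0$. Summing over $x$ by Proposition~\ref{prop:H} gives the third line in the definition of the lift.

For $u=1$ the weight is $v_{h-1}\sum_{\ell\mid\alpha}\ell^{2h-1}$. The substitution $x=\alpha/\ell$ gives the second line. The term $\alpha=0$ equals $v_3v_hP(0)$ and gives the first line. This proves \eqref{M3}.

By Proposition~\ref{prop:GW},
\begin{equation}\label{F3}
\taut F_3^{\CA_h}(P)=\frac{2(-1)^h}{v_h}\,M_{3,h}(P)\,\lambda_{h-1}\lambda_{h-2}\lambda_{h-3}.
\end{equation}
Since $\frac12\zeta(1-2a)=(-1)^a|B_{2a}|/4a$, we have
\[ (-1)^h\frac{v_{h-3}}{v_h}=-\frac{64\,h(h-1)(h-2)}{|B_{2h-4}||B_{2h-2}||B_{2h}|}. \]
The theorem follows. \qed

\subsection{Proof of Theorem~\ref{thm:poincare}}
For $h\geq6$, Proposition~\ref{prop:H} and \eqref{poincare} give
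\[ \sum_{f\neq0}\frac{\HH(f)}{f(\tau,1)^{2h}}=16\,\zeta(2h)\sum_{\xi\in\Gamma\backslash\Xi}\frac{\vol(\Gamma_\xi)}{f_\xi(\tau,1)^{2h}}=\frac{16\,\zeta(2h)}{v_h}M_{3,h}(1). \]
With \eqref{F3} this proves \eqref{poincare3}. Quasimodularity and \eqref{HAE} follow from \eqref{F3} and Theorem~\ref{thm:all g}. For the factor $2$ in the case $h=3$, note that Proposition~\ref{prop:GW} gives
\[ F_3^{\CA_3}(P)=-\frac{2}{v_3}M_{3,3}(P)\lambda_2\lambda_1,\qquad F_2^{\CA_3}(P)=-\frac1{v_3}M_{2,3}(P)\lambda_2\lambda_1. \]
\qed

\appendix
\section{Number-theoretic identities}\label{app}
\subsection{Proof of Proposition~\ref{prop:siegel}}
Explicit formulas for these densities are in \cite{HS}. We give a direct proof of the form we need. Fix $p$. Allow zeros among the elementary divisors $\delta_1|\cdots|\delta_j$ of $T$, and put $M=\bigoplus_{a\leq j}\mathfrak o_p/\delta_a\mathfrak o_p$. Let
\[ F_T(X)=\sum_NX^{\len(M/N)}, \]
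summed over submodules of finite index. Let $T'$ be obtained from $T$ by deleting $\delta_j$, and $T^-$ by replacing $\delta_j$ with $\delta_j/p$. Terms involving $T^-$ are omitted if $p\nmid\delta_j$.

A submodule $N$ which surjects onto the last summand is determined by its intersection $N'$ with the sum $M'$ of the other summands, and by an arbitrary element of $M'/N'$. The remaining submodules lie in the module attached to $T^-$. Hence
\begin{equation}\label{rec}
F_T(X)=XF_{T^-}(X)+F_{T'}(p^2X).
\end{equation}
If $\delta_j=0$ this reads $F_T(X)=F_{T'}(p^2X)/(1-X)$. So the proposition asserts that the Euler factor of $b_j(T,z)$ is
\begin{equation}\label{euler}
F_T(X)\prod_{a<j}(1-p^{2a-z}),\qquad X=p^{2j-1-z}.
\end{equation}
Both are power series in $p^{-z}$, so it suffices to take $z=2h$ with $h$ large.

Consider the pushforward of Haar measure under the map $\varphi\mapsto\varphi^*\omega$ from $\Hom(\BZ_p^{2j},V_h\otimes\BZ_p)$ to $\Alt_{2j}(\BZ_p)$. Its Fourier transform is $\nu^{-2h}$, as one checks on a single block. So the Euler factor is the density $\beta_h(T)$ of this measure at $T$.

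Let $y,y'$ be the basis of the last block of $T$. The $\varphi$ with $\varphi(y')$ divisible by $p$ contribute $X\beta_h(T^-)$. Let $\beta^*$ be the contribution of those for which $w=\varphi(y')$ is primitive. We claim that $\beta^*$ does not change when $\delta_j$ is replaced by $0$.

Split off a hyperbolic plane containing $w$, with complement $V_{h-1}$. The conditions on the pairings with $w$ fix one coordinate of each of the other vectors. On the lattice $L'$ of $T'$ we get $\varphi=\varphi'+c\,w$, with $\varphi':L'\to V_{h-1}\otimes\BZ_p$ and $c$ a linear form on $L'$. Let $v$ be the component of $\varphi(y)$ in $V_{h-1}\otimes\BZ_p$. The remaining conditions are
\[ \varphi'^*\omega=T',\qquad\omega(v,\varphi'(\cdot))=\pm\delta_jc. \]
The image of the linear map $v\mapsto\omega(v,\varphi'(\cdot))$ contains $T'(L',\cdot)$, and hence contains $\delta_jc$. So the number of solutions $v$ modulo any power of $p$ is the same as for $\delta_j=0$. This proves the claim.

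For a form $S\oplus(0)$ of any size $n$, the same case distinction for the null vector gives
\[ (1-p^{n-1-2h})\,\beta_h(S\oplus(0))=(1-p^{-2h})\,\beta_{h-1}(S). \]
Apply this twice and use induction on $j$:
\[ \beta^*=\frac{(1-p^{-2h})(1-p^{2-2h})}{1-p^{2j-2h}}\,\beta_{h-2}(T')=F_{T'}(p^2X)\prod_{a<j}(1-p^{2a-2h}). \]
So $\beta_h(T)$ and \eqref{euler} satisfy the same recursion, and they are equal.

If $T$ is non-degenerate, all forms congruent to $T$ modulo a suitable $p^N$ are equivalent to $T$. For every $h\geq j$ the density is then the part of the Siegel series with $p^Nx$ integral. This is a polynomial in $p^{-2h}$, so \eqref{euler} gives the density for all $h\geq j$. \qed

\subsection{Proof of Lemma~\ref{lem:closed}}
Let $n_a$ be the valuation of $\delta_a$ at $p$ and $n=\sum n_a$. The factor of $\sigma_s(T)$ at $p$ is $F_T(p^s)$, taken for the non-degenerate part of $T$. Apply \eqref{rec} at $X$ and at $1/X$, use $F_T(X)=X^nF_T(1/X)$, and eliminate $F_{T^-}$. This gives
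\[ (1-X)F_T(X)=F_{T'}(p^2X)-X^{n+1}F_{T'}(p^2/X). \]
For $u=2$ we get $F_T=\sum_{i\leq n_1}(p^2X)^i\sum_{l\leq n-2i}X^l$, which is \eqref{rank2}. For $u=3$ we then get
\[ F_T=\sum_{0\leq i\leq n_1}\ \sum_{0\leq l\leq n_1+n_2-2i}p^{4i+2l}\ \frac{X^{i+l}-X^{n+1-i-l}}{1-X}. \]
Since $n_1\leq n_2\leq n_3$, the involution
\[ (i,l)\mapsto(3i+2l-n-1,\ 2n+2-4i-3l) \]
preserves the set of indices with $3i+2l>n$. It fixes $2i+l$ and sends $i+l$ to $n+1-i-l$, so these terms cancel. The remaining terms give \eqref{rank3}, with $\ell=p^i$ and $a=p^l$. \qed

\subsection{Proof of Lemma~\ref{lem:D}}
Put $n=g-u$ and $m=j-u$. Let $W_0$ be the rational image of $\alpha$ and $N=\Pf(W_0)$, which divides $e_u(\alpha)$. Let $L$ be the projection of $V_g$ to $W_0^\perp$, and choose a self-dual lattice $L_1$ with $NL\subset L_1\subset L$. For $W=W_0\oplus W'$ with $W'\subset W_0^\perp$ we have
\[ \Pf(W)=N\,\Pf(L_1\cap W')/\iota(W'),\qquad\iota(W')=[L\cap W':L_1\cap W']. \]
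The index $\iota$ divides $N^{2m}$ and depends only on $L_1\cap W'$ modulo $N$.

Apply Lemma~\ref{lem:mass} to the centralizer of $\alpha$ acting on the $W'$. The factors acting on $W_0$ cancel in its proof, so the measure depends only on $n$ and $m$. On the Grassmannian $\mathrm{Gr}$ of $2m$-planes in $L_1\otimes\BZ_p$, the invariant measure is $|\Pf|_p^{-2n}$ times the canonical one. Hence $D_j(\alpha,t)$ is a constant multiple of $\vol(\Gamma_\alpha)N^{-t}\prod_pI_p$, where
\[ I_p=\int_{\mathrm{Gr}(\BZ_p)}|\Pf|_p^{\,y}\ |\iota|_p^{-t},\qquad y=t-2n, \]
and the locus $|\Pf|_p=1$ is given measure one.

Write $\zeta_p(s)=(1-p^{-s})^{-1}$. We use Igusa's integrals \cite{Ig}
\begin{align*}
\int_{\Alt_{2m}(\BZ_p)}|\Pf|_p^y&=\prod_{a<m}\frac{\zeta_p(y+1+2a)}{\zeta_p(1+2a)},\\
\int_{\Hom(\BZ_p^{2m},\,V_n\otimes\BZ_p)}|\Pf\varphi^*\omega|_p^y&=\prod_{a<m}\frac{\zeta_p(y+1+2a)\,\zeta_p(y+2n-2a)}{\zeta_p(1+2a)\,\zeta_p(2n-2a)}.
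\end{align*}
They follow by induction on $m$, on extracting the content of the first column of $\varphi$ and of the first row of the alternating matrix. Sort the $\varphi$ by the saturation of their image. Up to a constant, the second integral is then $\prod_{a<2m}\zeta_p(y+2n-a)$ times the integral of $|\Pf|_p^y$ over $\mathrm{Gr}(\BZ_p)$. So for $p\nmid N$, after cancellation,
\[ I_p=\prod_{a<m'}\frac{\zeta_p(t-2n+1+2a)}{\zeta_p(t-1-2a)}. \]
The Euler product of the denominators converges for $\mathrm{Re}\,t>2m'$. For $\alpha=0$ the constant is the leading coefficient $v_jv_{g-j}$ of the Dirichlet series.

For $p\mid N$ we integrate over frames $\varphi$ which are injective modulo $p$, and split them into classes modulo $N$. The index $\iota$ is constant on each class. The map $\varphi\mapsto\varphi^*\omega$ is smooth, so it sends the uniform measure on a class to the uniform measure on a coset $x_0+N\Alt_{2m}(\BZ_p)$. The radical of $x_0$ modulo $p$ lies in the reductions of both $W'$ and $W'^\perp$, so it has dimension at most $2m'$.

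Split off the blocks of $x_0$ which are not divisible by $N$ and take the Schur complement. This reduces the integral over the class to that of $|\Pf|_p^y$ over $N\Alt_{2c}(\BZ_p)$ with $c\leq m'$. Hence $I_p$ is $\prod_{a<m'}\zeta_p(y+1+2a)$ times a Laurent polynomial in $p^{-t}$. This polynomial is bounded, locally uniformly in $t$, by a fixed power of the $p$-part of $N$. The lemma follows. \qed

\end{document}
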